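\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newenvironment{subproof}{\noindent\emph{Subproof.}}{\hfill$\Box$\medskip}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\heading}[1]{\par\medskip\noindent\textbf{#1}\par\smallskip}

\begin{document}
\title{All sufficiently large connected graphs are antimagic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graph with $m$ edges is antimagic if its edges can be numbered $1,\ldots,m$ so that no two vertices have the same sum of incident numbers. Hartsfield and Ringel conjectured in 1990 that $K_2$ is the only connected graph without such a numbering. Deng proved that minimum degree 15 suffices for bipartite graphs, and Deng and Yu recently proved that minimum degree 7 suffices for all graphs, even with prescribed vertex weights.

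We prove the conjecture of Hartsfield and Ringel for all sufficiently large graphs. For the weighted problem we show that minimum degree 2 suffices in all sufficiently large graphs, which is best possible. The proof combines a reduction to weighted trees and unicyclic graphs, Kahn's theorem on fractional matchings, and a system of switches that removes the last coincidences between sums.
\end{abstract}

\maketitle

\section{Introduction}

Graphs in this paper are finite and simple, and undefined terms are as in \cite{Diestel}. A \emph{labeling} of a graph $G=(V,E)$ with $m$ edges is a bijection $f:E\to[m]=\{1,\ldots,m\}$. Given weights $w:V\to\mathbb R$, the \emph{sum} of a vertex $v$ is
\[
\sigma_f(v)=w(v)+\sum_{e\ni v}f(e).
\]
We call $f$ \emph{$w$-antimagic} if these sums are pairwise distinct. The graph is \emph{antimagic} if it has such a labeling for $w=0$, and \emph{weighted-$0$-antimagic} if it has one for every $w$ (see \cite{MZ,WZ}). The central problem of the subject is the following.

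\begin{conj}[Hartsfield and Ringel \cite{HR}]\label{c1}
Every connected graph with at least three vertices is antimagic.
\end{conj}

Alon, Kaplan, Lev, Roditty and Yuster \cite{Alon} proved Conjecture~\ref{c1} for graphs of order $n$ and minimum degree at least $C\log n$. Eccles \cite{Eccles} proved it for average degree at least $4182$. It is also known for regular graphs \cite{BBV,CLPZ,Cranston}, for trees with at most one vertex of degree two \cite{KLR,LWZ}, and for caterpillars \cite{LMST}, but not for trees in general. The survey \cite{Gallian} lists many further classes.

The results closest to ours concern small constant minimum degree. Deng \cite{Deng} showed that minimum degree $15$ forces a bipartite graph to be antimagic. Deng and Yu \cite{DY} then showed that every graph of minimum degree at least $7$ is weighted-$0$-antimagic, and proposed the following.

\begin{conj}[Deng and Yu \cite{DY}]\label{c2}
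Minimum degree at least three forces a graph to be weighted-$0$-antimagic.
\end{conj}

We prove both conjectures for all but finitely many graphs.

\begin{thm}\label{t1}
There is an integer $n_0$ such that every connected graph with at least $n_0$ vertices is antimagic. The same holds for graphs with at least $n_0$ vertices in which every component contains a cycle.
\end{thm}

\begin{thm}\label{t2}
There is an integer $n_1$ such that every graph with at least $n_1$ vertices and minimum degree at least $2$ is weighted-$0$-antimagic.
\end{thm}

The degree bound in Theorem~\ref{t2} is sharp. If the leaves of $K_{1,m}$ have weight $0$ and the center has weight $1-m(m+1)/2$, then the center and some leaf both have sum $1$. A bound on the order is also necessary, since $C_4$ is not weighted-$0$-antimagic (see \cite{DY,MZ}). We obtain no explicit values of $n_0$ and $n_1$, and we do not settle the two conjectures below these orders. There the results of \cite{Deng,DY} are not superseded.

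The proofs in \cite{Deng,DY,Eccles} separate sums by congruences, which takes several edges at each vertex. We instead discard edges until about one edge per vertex is left, and then work in three stages.
\begin{itemize}
\item A small part of the graph is labeled at random, and a random set of integers is set aside.
\item A hypergraph matching extends this to a labeling in which few vertices share a sum.
\item Exchanges with the randomly labeled part move the offending sums to integers that were set aside.
\end{itemize}
This scheme follows the nibble method of R\"odl \cite{Rodl} and the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. Related methods have been applied to graceful and harmonious labelings of trees \cite{AAGH,LPW,MPS,MP}. Our reduction uses the familiar device of labeling reserved edges in the order of the partial sums, as in \cite{Cranston,Deng,Eccles}.

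Section 2 collects the lemmas. Section 3 proves a weighted theorem for trees and for graphs with unicyclic components, and deduces Theorems~\ref{t1} and~\ref{t2} from it.

\section{Terminology and lemmas}

We write $n$ and $m$ for the order and size of the graph under discussion, and $E(v)$ for the set of edges at $v$. A \emph{leaf} is a vertex of degree one, and its edge is \emph{pendant}. A vertex of degree at least two is \emph{internal}. The notation $\sigma_X(v)$ is also used when $X$ is any integer function on $E(v)$.

A \emph{frame} is a graph with at least four vertices that is either a tree or has exactly one cycle in each component. A frame has $m\in\{n-1,n\}$, and none of its subgraphs has more edges than vertices. Each of its components has at least three edges, so the sets $E(v)$ are nonempty and pairwise distinct.

We use two known results.

\begin{lemma}[Kahn \cite{Kahn}]\label{kahn}
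For every integer $r\ge2$ and every $\xi>0$ there is $\zeta>0$ with the following property. Let $\mathcal H$ be a hypergraph whose edges have size at most $r$. Let $p:E(\mathcal H)\to[0,1]$ satisfy $\sum_{h\ni a}p(h)\le1$ for every vertex $a$, and $\sum_{h\ni a,b}p(h)<\zeta$ for all distinct vertices $a,b$. Then $\mathcal H$ has a matching with at least $(1-\xi)\sum_hp(h)$ edges.
\end{lemma}

\begin{lemma}[McDiarmid \cite{McD}]\label{mcd}
Let $N$ be a function of $k$ independent random variables, and suppose that changing one variable changes $N$ by at most $L$. Then $\PP(N\le\EE N-s)\le\exp(-2s^2/(kL^2))$ for $s>0$.
\end{lemma}

The next three lemmas describe the structure of frames.

\begin{lemma}\label{span}
Let $H$ have at least four vertices, and let it be connected or have a cycle in every component. Then $H$ has a spanning frame whose leaves are pairwise nonadjacent in $H$.
\end{lemma}

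\begin{proof}
If $H$ is a tree, take $H$ itself. Otherwise take in each component a depth-first search tree, rooted at a vertex $r$ that lies on a cycle. Every edge of the component joins a vertex to one of its ancestors, so the leaves other than $r$ are pairwise nonadjacent. Add one further edge to this tree, choosing an edge at $r$ if $r$ is a leaf of the tree.
\end{proof}

\begin{lemma}\label{cut}
Let $F$ be a frame and $D$ a positive integer. There is a set $R$ of at most $4n/D$ vertices such that each component of $F-R$ has at most $D$ vertices and meets at most $D^2$ edges of $F$.
\end{lemma}

\begin{proof}
Put into $R$ all vertices of degree greater than $D$. Also put into $R$ one vertex from the cycle of each unicyclic component with more than $D$ vertices. This takes at most $2n/D+n/D$ vertices, and every remaining component with more than $D$ vertices is a tree. Root such a tree and choose a minimal rooted subtree with more than $D$ vertices. Put its root into $R$, detach the subtree, and repeat. Each step disposes of more than $D$ vertices, so there are at most $n/D$ steps.
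\end{proof}

\begin{lemma}\label{match}
Let $F$ be a frame with matching number $\nu$.
\begin{itemize}
\item[(i)] $F$ has an induced matching $M$ with at least $\nu/3$ edges such that, whenever $uu'\in M$ and $u$ has degree two, the neighbor of $u$ other than $u'$ is not a leaf.
\item[(ii)] $F$ has at most $4\nu$ internal vertices.
\end{itemize}
\end{lemma}

\begin{proof}
Take a maximum matching $M_0$ with as many pendant edges as possible. Suppose that $uu'\in M_0$, that $u$ has degree two, and that its other neighbor $v$ is a leaf. Then $u'$ is not a leaf, because no component has only two edges. Replacing $uu'$ by $uv$ gives more pendant edges, a contradiction. Next, $V(M_0)$ spans at most $2\nu$ edges, so at most $\nu$ edges join different members of $M_0$. By Tur\'an's theorem, some $\nu/3$ or more members of $M_0$ form an induced matching. This proves (i).

If $k$ internal vertices lie outside $V(M_0)$, they send at least $2k$ edges to $V(M_0)$. Hence $2k\le k+2\nu$, which gives (ii).
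\end{proof}

Under random labels, the expected number of vertices with a given sum may be close to $1$. The following lemma shows that this happens for only a few integers, so there is room to set integers aside.

\begin{lemma}\label{window}
Let $F$ be a frame, let $w:V(F)\to\ZZ$ be injective on the leaves, and let $0<\eta<1$. Give the edges independent uniform labels $X(e)\in[m]$, and put $\lambda(t)=\sum_v\PP(\sigma_X(v)=t)$. Then $\lambda(t)\le n/m$ for all integers $t$, and $\lambda(t)\le n/m-\eta^2/4$ for all but at most $\eta m+1$ of them.
\end{lemma}

\begin{proof}
Each term of $\lambda(t)$ is at most $1/m$. Let $t'-t\ge\eta m$. The sum of two uniform labels equals $s$ with probability $\max\{0,m-|s-m-1|\}/m^2$. Conditioning on all but two labels at an internal vertex $v$, we obtain
\begin{equation}\label{e1}
\PP(\sigma_X(v)=t)+\PP(\sigma_X(v)=t')\le(2-\eta/2)/m.
\end{equation}
A leaf $v$ also satisfies \eqref{e1} unless both $t-w(v)$ and $t'-w(v)$ lie in $[m]$. Since the leaves have distinct weights, this exception concerns at most $(1-\eta)m$ leaves. So \eqref{e1} holds for at least $\eta m$ vertices, and $\lambda(t)+\lambda(t')\le2n/m-\eta^2/2$. Thus any two integers at which $\lambda$ exceeds $n/m-\eta^2/4$ differ by less than $\eta m$.
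\end{proof}

The last lemma handles graphs that consist almost entirely of leaves. Haslegrave \cite{Has} earlier used the probability that two sums agree in a random labeling to prove the local antimagic conjecture.

\begin{lemma}\label{few}
Let $G$ have no component $K_1$ or $K_2$, and let it have $i$ internal vertices. If $m>2i^216^i$, then $G$ is antimagic.
\end{lemma}

\begin{proof}
Take $w=0$ and a uniformly random labeling $f$. For distinct internal vertices $u,v$, the function $\phi=\mathbf 1_{E(u)}-\mathbf 1_{E(v)}$ on the edges is not constant. Choose $e_0$ in a smallest nonempty level set of $\phi$. Then at least $m/2$ edges $e$ have $\phi(e)\ne\phi(e_0)$. If $\sigma_f(u)=\sigma_f(v)$, exchanging the labels of $e_0$ and such an edge $e$ gives a labeling $f'$ with
\[
\sigma_{f'}(u)-\sigma_{f'}(v)=(\phi(e_0)-\phi(e))(f'(e_0)-f'(e)).
\]
So $f'$ and $\phi(e)$ determine $e$, and each $f'$ arises at most twice. Hence $\PP(\sigma_f(u)=\sigma_f(v))\le4/m$, and the probability that some two internal vertices have equal sums is at most $2i^2/m<16^{-i}$.

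Now fix two edges at each internal vertex. Since $m\ge8i$, all these edges have labels greater than $m/2$ with probability at least $4^{-2i}$. So in some labeling the internal vertices have distinct sums, all greater than $m$. The sums of the leaves are distinct and at most $m$.
\end{proof}

\section{Proof of the main results}

Both main theorems follow from the next statement.

\begin{thm}\label{t3}
There is an integer $n_1\ge4$ such that, if $F$ is a frame with at least $n_1$ vertices and $w:V(F)\to\ZZ$ is injective on the leaves, then $F$ has a $w$-antimagic labeling.
\end{thm}

\begin{proof}[\textbf{Proof of Theorem \ref{t3}}]
Suppose there is a sequence of counterexamples $(F,w)$ with $n\to\infty$. All asymptotic notation refers to this sequence and is uniform in the vertices, integers and requests considered below. We always take $n$ to be large. Let $\nu$ be the matching number of $F$. After passing to a subsequence, one of the following holds.
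\begin{itemize}
\item[] \textbf{Case A.} $\nu\ge\varepsilon n$ for a constant $\varepsilon\in(0,1/2]$.
\item[] \textbf{Case B.} $\nu=o(n)$. In this case we put $\varepsilon=1/2$.
\end{itemize}
Define the constants
\[
\eta=\varepsilon/200,\qquad\tau=\eta^2/5,\qquad\theta=\tau^6\varepsilon/9,\qquad\gamma=\theta/300.
\]
With $\lambda$ as in Lemma~\ref{window}, let $W=\{t\in\ZZ:\lambda(t)>1-\tau\}$. That lemma gives $|W|\le2\eta n$ and $\lambda(t)\le1+o(1)$ for all $t$.

\heading{1. Pieces, tokens and switches.}

We define \emph{pieces} $P$, each with a vertex set $V(P)$ and an edge set $E(P)$, and a random function $X$ on their edges that is independent between different pieces. We also define disjoint sets of labels, called \emph{tokens}, and a family of \emph{switches}, each with two \emph{ends}.

\heading{1.1. The definitions in Case A.}

Apply Lemma~\ref{cut} with $D=\lceil4/\gamma^2\rceil$ to obtain $R$, and put $K=D^2$. A piece consists of the vertices of a component of $F-R$ and all edges of $F$ that meet them. The labels $X(e)$ are independent and uniform in $[m]$. The tokens are the single labels. The switches are the edges of the matching $M$ of Lemma~\ref{match}(i) that avoid $R$. There are at least $\varepsilon n/3-\gamma^2n\ge\varepsilon n/4$ of them.

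\heading{1.2. The definitions in Case B.}

By Lemma~\ref{match}(ii), $F$ has $o(n)$ internal vertices. At each of them, list the adjacent leaves by increasing weight and split the list into consecutive pairs, leaving at most one leaf unpaired. Each pair $y,y'$, where $w(y)<w(y')$, forms a piece with its pendant edges $g,g'$. This piece is also a switch, with ends $y$ and $y'$. Let $R$ be the set of the $o(n)$ vertices in no piece, and put $K=2$. Different pairs at the same internal vertex have different total weights, so
\begin{equation}\label{e2}
\text{each value of $w(y)+w(y')$ occurs for $o(n)$ pieces.}
\end{equation}
With $k=\lfloor m/4\rfloor$, the tokens are
\[
\{z,m+1-z\}\quad(1\le z\le k)\qquad\text{and}\qquad\{z,m+2-z\}\quad(k+2\le z\le2k).
\]
These $2k-1$ pairs are disjoint and cover all but at most five labels. To define $X$ on a piece, choose a token uniformly and give its labels to $g,g'$ in random order.

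\heading{1.3. Properties common to both cases.}

\begin{itemize}
\item[(P1)] The sets $V(P)$ partition $V(F)\setminus R$, and $|R|\le\gamma^2n$. The sets $E(P)$ are disjoint, $|V(P)|,|E(P)|\le K$, and $E(v)\subseteq E(P)$ for $v\in V(P)$.
\item[(P2)] Each switch lies in one piece, and no two switches share an end. In particular there are at most $n/2$ switches.
\item[(P3)] Each label $X(e)$, and each sum $\sigma_X(v)$ with $v\notin R$, takes any given value with probability at most $(1+o(1))/m$. The expected number of $v\notin R$ with $\sigma_X(v)=t$ is at most $(1+o(1))\lambda(t)$.
\item[(P4)] Two given edges of one piece have equal labels with probability $O(1/m)$. The same bound holds for the sums of two given vertices of one piece.
\end{itemize}

\heading{2. A supply of usable switches.}

A switch will trade its labels for labels found elsewhere in the graph. A request records what is needed to predict the sums created by such a trade.

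\heading{2.1. Requests and targets.}

Let $I=\{w(v)+j:v\in V(F),\ j\in\ZZ,\ |j|\le m^2\}$.

In Case A, a \emph{request} consists of a label $x$ and a set $A^+\subseteq I$ with at most two elements; we put $A^-=\emptyset$. Every switch $g=uu'$ is \emph{eligible} for it. With $z=X(g)$, the \emph{targets} of the switch are
\[
\sigma_X(u)-z+x,\qquad\sigma_X(u')-z+x,\qquad\alpha+z\quad(\alpha\in A^+).
\]

In Case B, a \emph{request} consists of labels $x<x'$ with $x+x'\in\{m+1,m+2\}$ and sets $A^+,A^-\subseteq I$ with at most two elements each. A switch is \emph{eligible} if $X(g)+X(g')=x+x'$. With $z=X(g)$, the \emph{targets} of an eligible switch are
\[
w(y)+x,\qquad w(y')+x',\qquad\alpha+z\quad(\alpha\in A^+),\qquad\alpha-z\quad(\alpha\in A^-).
\]

In both cases there are $n^{O(1)}$ requests, and a switch has at most six targets, counted with multiplicity. An eligible switch is \emph{clean} if its targets are distinct, avoid $W$, and differ from the sums $\sigma_X(v)$ in its piece and from the targets of the other switches in its piece.

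\begin{claim}\label{clean}
Fix a request, and let $\mu(t)$ be the expected number of targets, over all eligible switches, that equal $t$. Then $\mu(t)\le5$ for all $t$, and the expected number of clean switches is at least $\varepsilon n/6$.
\end{claim}

\begin{subproof}
Targets of the form $w(v)+x$ or $w(v)+x'$, where $v$ is a leaf, contribute at most $2$ to $\mu(t)$, because leaves have distinct weights. A switch has at most four other targets, and each equals $t$ with probability at most $(1+o(1))/m$. So $\mu(t)\le4+o(1)$.

The expected number of eligible switches is at least $\varepsilon n/4$; in Case B it is $(1/4-o(1))n$. The expected number with a target in $W$ is at most $5|W|\le\varepsilon n/20$. It remains to show that, in expectation, only $O(1)$ switches are spoiled by coincidences inside a piece.

In Case A, each target and each sum is a constant plus the sum of $X$ over a set of edges, its \emph{support}. The supports have the forms $\{g\}$, $E(u)\setminus\{g\}$ and $E(v)$, where $g$ is a switch and $u$ is an end of $g$. Two quantities with different supports are equal with probability at most $1/m$, and there are $O(n)$ comparisons in all. We check the possibilities for equal supports.
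\begin{itemize}
\item Two targets $\alpha+z$ of the same switch are different.
\item If $\{g\}=E(v)$, then $v$ is a leaf, and equality of values requires $w(v)\in A^+$. This concerns at most two switches.
\item A set $E(u)\setminus\{g\}$ contains no switch, since $M$ is a matching.
\item The sets $E(u)\setminus\{g\}$ belonging to different ends $u$ are disjoint, since $M$ is induced. If two are empty, both ends are leaves, and their targets $w(u)+x$ differ.
\item If $E(u)\setminus\{g\}=E(v)$, then $u$ has degree two and $v$ is a leaf joined to $u$ by an edge other than $g$. Lemma~\ref{match}(i) excludes this.
\end{itemize}

In Case B, the targets of an eligible switch and the sums of its ends are affine functions of $z$ with slope $0$, $1$ or $-1$. Functions with different slopes agree for at most one $z$. The two constant ones satisfy $w(y)+x<w(y')+x'$. Two others with the same slope agree only if $w(y)\in A^+$ or $w(y')+x+x'\in A^-$, which concerns at most four switches.
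\end{subproof}

\heading{2.2. Freezing pieces and reserving sums.}

\emph{Freeze} each piece with probability $\gamma$, and put each integer outside $W$ into a set $T$ with probability $\tau$. These choices are independent of one another and of $X$. Let $Z$ be the set of sums $\sigma_X(v)$ of the vertices in frozen pieces.

\begin{claim}\label{supply}
With probability $1-o(1)$, the following holds for every request. There are at least $\theta\gamma n$ eligible switches in frozen pieces whose targets, taken together, are all distinct and lie in $T\setminus Z$.
\end{claim}

\begin{subproof}
Fix a request. Let $N$ be the largest size of a family of eligible switches in frozen pieces whose targets are all distinct and avoid $W\cup Z$.

Consider coincidences between a target from one frozen piece and a target or sum from another frozen piece. By independence, (P3) and Claim~\ref{clean}, their expected number is at most
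\[
\gamma^2\sum_t\mu(t)(\mu(t)+2)\le21\gamma^2n,
\]
since $\sum_t\mu(t)\le3n$. Start with the clean switches in frozen pieces and delete at most one switch for each coincidence. This shows that
\[
\EE N\ge\gamma\varepsilon n/6-21\gamma^2n\ge\gamma\varepsilon n/7.
\]
Changing the random choices for one piece changes $N$ by at most $2K$. Indeed, a family loses at most $K$ switches in that piece, and each of the at most $K$ new sums is a target of at most one member of the family. By Lemma~\ref{mcd}, $N\ge\gamma\varepsilon n/8$ with probability $1-e^{-\Omega(n)}$.

Now fix such a family and reveal $T$. Each member has all its targets in $T$ with probability at least $\tau^6$, independently of the others. By Lemma~\ref{mcd} again, at least $\tau^6\gamma\varepsilon n/9=\theta\gamma n$ members do so, with probability $1-e^{-\Omega(n)}$. A union bound over the requests finishes the argument.
\end{subproof}

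\heading{3. A labeling with few equal sums.}

\begin{claim}\label{almost}
With probability at least $1/2-o(1)$, there are a labeling $f_0$ of $F$ and a set $B$ of at most $12\gamma^2n$ vertices such that
\begin{itemize}
\item[(a)] the sums $\sigma_{f_0}(v)$ with $v\notin B$ are distinct, and none lies in $T\setminus Z$;
\item[(b)] if $v\notin B$ lies in a frozen piece, then $f_0=X$ on $E(v)$.
\end{itemize}
\end{claim}

\begin{subproof}
We label the unfrozen pieces by means of a hypergraph matching.

\smallskip\noindent\textbf{Step 1.} The hypergraph.

Its vertices, called \emph{points}, are of three separate kinds: the pieces, the tokens, and the integers that are possible sums. For a piece $P$, let $S_P$ be the random set consisting of $P$, the tokens used by $X$ on $E(P)$, and the sums $\sigma_X(v)$ for $v\in V(P)$. Thus $|S_P|\le2K+1$. For distinct points $a,b$ put
\[
\pi_P(a)=\PP(a\in S_P),\qquad d(a)=\sum_P\pi_P(a),\qquad d(a,b)=\sum_P\PP(a,b\in S_P).
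\]
Let $\tau_a=\tau$ if $a$ is a sum outside $W$, and $\tau_a=0$ otherwise. We claim that
\begin{equation}\label{e3}
d(a)\le(1+o(1))(1-\tau_a),\qquad d(a,b)=o(1).
\end{equation}
The first bound is immediate for pieces and tokens, and follows from (P3) for sums. If $a$ is not a piece, then $\pi_P(a)=O(1/m)$ for every $P$. This gives the second bound when $a$ or $b$ is a piece.

For the other pairs in Case A, note that two linear forms in the labels with distinct nonempty supports and coefficients in $\{0,1\}$ are linearly independent. They therefore take prescribed values with probability at most $1/m^2$. Among the forms $X(e)$ and $\sigma_X(v)-w(v)$, equal supports occur only for a leaf $v$ and its edge. A given label and a given sum then determine $w(v)$, and hence $v$. So $d(a,b)=O(1/m)$.

In Case B, $S_P$ contains only one token. A given token and a given sum leave at most two possibilities for the weight of the leaf concerned, so $d(a,b)=O(1/m)$ for such a pair. Two given sums leave at most two possibilities for $w(y)+w(y')$, so $d(a,b)=o(1)$ by \eqref{e2}. This proves \eqref{e3}.

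Call an outcome of $X$ on $P$ \emph{proper} if it repeats no label and no sum. The edges $h$ of our hypergraph are the sets $S_P$ given by proper outcomes. If $P$ is the piece in $h$, let $p(h)$ be the probability that the outcome on $P$ is proper and $S_P=h$. Put $p(a)=\sum_{h\ni a}p(h)\le d(a)$. By (P4), $p(P)=1-o(1)$ for every piece $P$.

\smallskip\noindent\textbf{Step 2.} The surviving points.

A point \emph{survives} if it lies in no $S_P$ with $P$ frozen and is not a sum belonging to $T$. By \eqref{e3}, the probability that $a$ survives is
\begin{equation}\label{e4}
q(a)=(1-\tau_a)\prod_P(1-\gamma\pi_P(a))\ge(1-o(1))(1-\tau_a)(1-\gamma).
\end{equation}
In particular $q(P)=1-\gamma$ for a piece $P$. For any set $Y$ of at most $4K+2$ points,
\begin{equation}\label{e5}
\PP(\text{all points of $Y$ survive})=(1+o(1))\prod_{a\in Y}q(a).
\end{equation}
To see this, note that the left side equals $\prod_{a\in Y}(1-\tau_a)\prod_P(1-\gamma\PP(Y\cap S_P\ne\emptyset))$. By the Bonferroni inequalities, the factor for $P$ differs from $\prod_{a\in Y}(1-\gamma\pi_P(a))$ by at most
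\[
\sum_{\{a,b\}\subseteq Y}\bigl(\PP(a,b\in S_P)+\pi_P(a)\pi_P(b)\bigr).
\]
Summed over $P$, this is $o(1)$ by \eqref{e3} and the bound $\pi_P(a)=O(1/m)$ for points other than pieces. All factors lie in $[0,1]$, and the numbers $q(a)$ are bounded away from zero. So \eqref{e5} follows.

\smallskip\noindent\textbf{Step 3.} The matching.

Define
\[
p'(h)=\frac{(1-\gamma)\,p(h)}{\prod_{a\in h}q(a)}
\]
if all points of $h$ survive, and $p'(h)=0$ otherwise. Put $p'(a)=\sum_{h\ni a}p'(h)$. Condition on the survival of $a$. By \eqref{e5}, the mean of $p'(a)$ is
\[
\bar p(a)=(1+o(1))\frac{(1-\gamma)\,p(a)}{q(a)}.
\]
This is at most $1+o(1)$ by \eqref{e3} and \eqref{e4}, and it equals $1+o(1)$ when $a$ is a piece.

In the second moment of $p'(a)$, the pairs of edges with $h\cap h'=\{a\}$ contribute at most $(1+o(1))\bar p(a)^2$, again by \eqref{e5}. The remaining pairs contribute at most a constant times
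\[
\sum_{h\ni a}p(h)\sum_{b\in h\setminus\{a\}}d(a,b)=o(1)\,p(a).
\]
So the conditional variance of $p'(a)$ is $o(1)\,p(a)$.

Put $\xi=\gamma^2/K$, and call $a$ \emph{heavy} if $p'(a)>1+\xi$. A heavy point survives and satisfies $p'(a)-\bar p(a)\ge\xi/2$, so $p'(a)=O((p'(a)-\bar p(a))^2)$. Since $\sum_ap(a)=O(n)$, we get
\[
\EE\sum_{a\text{ heavy}}p'(a)=o(n)\qquad\text{and}\qquad\EE\sum_{P\text{ unfrozen}}|p'(P)-1|=o(n).
\]
By Markov's inequality, both sums are $o(n)$ with probability $1-o(1)$. Suppose they are, and let $n'$ be the number of unfrozen pieces. Keep the edges whose points all survive and are not heavy, with weights $p'(h)/(1+\xi)$. Their total weight is at least $(n'-o(n))/(1+\xi)$. The weight at each point is at most $1$, and the weight at each pair of points is $o(1)$ by \eqref{e3}. Lemma~\ref{kahn} now gives a matching that covers at least $n'-3\xi n$ unfrozen pieces. The other unfrozen pieces have at most $3\gamma^2n$ vertices in total.

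\smallskip\noindent\textbf{Step 4.} The labeling.

A \emph{clash} is a pair of edges in frozen pieces with equal labels under $X$, or a pair of vertices in frozen pieces with equal sums under $X$. By (P3) and (P4), the expected number of clashes is at most
\[
\gamma^2\left(\binom m2+\binom n2\right)\frac{1+o(1)}m+O(1)=(1+o(1))\gamma^2n.
\]
So with probability at least $1/2-o(1)$ there are at most $2\gamma^2n$ clashes and the matching of Step 3 exists.

Label each piece covered by the matching with a proper outcome that gives its hyperedge. Give the label $X(e)$ to each edge $e$ of a frozen piece that is in no clash. No label has been used twice, so this extends to a labeling $f_0$ of $F$. Let $B$ consist of $R$, the vertices of the uncovered unfrozen pieces, the vertices in clashes, and the ends of the edges in clashes. Then $|B|\le(1+3+8)\gamma^2n$, and (b) holds. The vertices outside $B$ in frozen pieces have distinct sums in $Z$. Those in unfrozen pieces have distinct sums outside $T\cup Z$. This gives (a).
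\end{subproof}

\heading{4. Removing the remaining equal sums.}

Fix an outcome for which the conclusions of Claims~\ref{supply} and~\ref{almost} both hold. Starting from $f_0$ and $B_0=B$, we construct labelings $f_j$ and sets $B_j\supseteq B$ such that
\begin{itemize}
\item[(i)] $f_j=f_0$ on $E(v)$ for every $v\notin B_j$;
\item[(ii)] $|B_j|\le|B|+8j$;
\item[(iii)] the sums under $f_j$ take at least $n-|B|+j$ different values.
\end{itemize}
By (iii), $j\le|B|$, so $|B_j|\le108\gamma^2n$. It suffices to construct $f_{j+1}$ whenever $f_j$ is not $w$-antimagic. Write $\sigma=\sigma_{f_j}$, and let $v_1\ne v_2$ satisfy $\sigma(v_1)=\sigma(v_2)$.

\heading{4.1. Choosing a request.}

In Case A, choose an edge $e$ that meets exactly one of $v_1,v_2$. Put $x=f_j(e)$, and let $\kappa(v)=\mathbf 1_{E(v)}(e)$ for each vertex $v$.

In Case B, consider $\phi=\mathbf 1_{E(v_1)}-\mathbf 1_{E(v_2)}$. It is not constant, because $E(v_1)$ and $E(v_2)$ are distinct and nonempty. List the edges in the order of the labels $1,m,2,m-1,\ldots$, in which consecutive labels add up to $m+1$ or $m+2$. Some two consecutive edges have different values of $\phi$. Call them $e,e'$, with labels $x<x'$, and let $\kappa(v)=\mathbf 1_{E(v)}(e)-\mathbf 1_{E(v)}(e')$.

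In both cases $\kappa(v_1)\ne\kappa(v_2)$. Complete the request by setting
\[
A^+=\{\sigma(v)-x:\kappa(v)=1\},\qquad A^-=\{\sigma(v)+x:\kappa(v)=-1\}.
\]

\heading{4.2. Choosing a switch.}

Claim~\ref{supply} gives a family of at least $\theta\gamma n=300\gamma^2n$ switches for this request. At most $|B_j|$ of them have an end in $B_j$, and at most four have an end on $e$ or $e'$. By (a) and (i), only vertices of $B_j$ can have their current sums in $T\setminus Z$. Since the targets are distinct, at most $|B_j|$ switches of the family have a target that is a current sum. As $2|B_j|+4<300\gamma^2n$, some switch has none of these defects. By (b) and (i), all edges at its ends still carry their labels from $X$.

\heading{4.3. The exchange.}

Let $z=X(g)$ for this switch. Exchange the labels of $e$ and $g$. In Case B, also exchange the labels of $e'$ and $g'$. Call the result $f_{j+1}$, and form $B_{j+1}$ by adding to $B_j$ the ends of the edges involved. Then (i) and (ii) persist.

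The two ends of the switch now have its first two targets as their sums. Every other vertex $v$ has the new sum
\[
\sigma(v)+\kappa(v)(z-x).
\]
In Case B this includes the common vertex of $g$ and $g'$, because the total label on these two edges is $x+x'$ both before and after the exchange. If $\kappa(v)=\pm1$, the new sum is the target $\alpha\pm z$ with $\alpha=\sigma(v)\mp x$.

The targets are distinct, and none of them was a sum under $f_j$. So two vertices have equal sums under $f_{j+1}$ only if they had equal sums under $f_j$ and have the same value of $\kappa$. The partition of the vertices by their sums is therefore refined, and $v_1$ is separated from $v_2$. This proves (iii) for $f_{j+1}$.

After at most $|B|$ exchanges we reach a $w$-antimagic labeling of $F$. This contradicts the choice of $(F,w)$ and proves Theorem~\ref{t3}.
\end{proof}

It remains to pass from frames to general graphs.

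\begin{lemma}\label{lift}
Let $G$ be a graph with integer vertex weights $w$. Let $H$ be an induced subgraph with at least $n_1$ vertices, all of degree at least two in $G$. Suppose that $H$ is connected or has a cycle in every component. Then there are a labeling of $G$ and an integer $k$ such that
\begin{itemize}
\item[(i)] the vertices of $H$ have distinct sums;
\item[(ii)] every vertex of $H$ meets an edge with label greater than $k$, and all edges outside $H$ have labels at most $k$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F$ be a spanning frame of $H$ given by Lemma~\ref{span}. Let $l$ be its number of leaves, and put $k=|E(G)|-|E(F)|$. At each leaf $y$ of $F$ choose an edge $e_y\notin E(F)$. The leaves of $F$ are nonadjacent in $G$, so $e_y$ meets no other leaf of $F$.

Label the edges outside $F$ other than the $e_y$ with $l+1,\ldots,k$ arbitrarily. Order the leaves of $F$ so that their weighted partial sums are nondecreasing, and give the edges $e_y$ the labels $1,\ldots,l$ in this order. The partial sums of the leaves are now distinct.

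For $v\in V(F)$, let $w'(v)$ be the weighted partial sum of $v$ plus $k$ times its degree in $F$. Then $w'$ is injective on the leaves of $F$, so Theorem~\ref{t3} gives a $w'$-antimagic labeling $f$ of $F$. Give each edge $e\in E(F)$ the label $k+f(e)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t2}}]
As observed in \cite{DY}, we may assume that $w$ is integral, since sums that are distinct for $\lfloor w\rfloor$ are distinct for $w$. Every component of $G$ contains a cycle, so Lemma~\ref{lift} applies with $H=G$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t1}}]
Put $n_0=2n_1^216^{n_1}+2$, and let $G$ be as in the theorem. Then $G$ has no component $K_1$ or $K_2$, and $m\ge n-1>2n_1^216^{n_1}$. If $G$ has fewer than $n_1$ internal vertices, it is antimagic by Lemma~\ref{few}.

Otherwise, let $H$ be the subgraph induced by the internal vertices. It is connected or has a cycle in every component. Apply Lemma~\ref{lift} with $w=0$. The internal vertices receive distinct sums greater than $k$. The sums of the leaves are the labels of distinct edges outside $H$, so they are distinct and at most $k$. Hence the labeling is antimagic.
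\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Diestel} R. Diestel, Graph Theory, 3rd ed., Springer, 2005.

\bibitem{MZ} M. Matamala and J. Zamora, Weighted antimagic labeling, Discrete Appl. Math. 245 (2018).

\bibitem{WZ} T.-L. Wong and X. Zhu, Antimagic labelling of vertex weighted graphs, J. Graph Theory 70 (2012).

\bibitem{HR} N. Hartsfield and G. Ringel, Pearls in Graph Theory, Academic Press, Boston, 1990.

\bibitem{Alon} N. Alon, G. Kaplan, A. Lev, Y. Roditty, and R. Yuster, Dense graphs are antimagic, J. Graph Theory 47 (2004), 297--309.

\bibitem{Eccles} T. Eccles, Graphs of large linear size are antimagic, J. Graph Theory 81 (2016), 236--261.

\bibitem{BBV} K. B\'erczi, A. Bern\'ath, and M. Vizer, Regular graphs are antimagic, Electron. J. Combin. 22 (2015), Paper 3.34.

\bibitem{CLPZ} F.-H. Chang, Y.-C. Liang, Z. Pan, and X. Zhu, Antimagic labeling of regular graphs, J. Graph Theory 82 (2016), 339--349.

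\bibitem{Cranston} D. W. Cranston, Regular bipartite graphs are antimagic, J. Graph Theory 60 (2009), 173--182.

\bibitem{KLR} G. Kaplan, A. Lev, and Y. Roditty, On zero-sum partitions and anti-magic trees, Discrete Math. 309 (2009), 2010--2014.

\bibitem{LWZ} Y.-C. Liang, T.-L. Wong, and X. Zhu, Anti-magic labeling of trees, Discrete Math. 331 (2014), 9--14.

\bibitem{LMST} A. Lozano, M. Mora, C. Seara, and J. Tey, Caterpillars are antimagic, Mediterr. J. Math. 18 (2021), Paper 39.

\bibitem{Gallian} J. Gallian, A dynamic survey of graph labeling, Electron. J. Combin., Dynamic Survey 6.

\bibitem{Deng} K. Deng, Bipartite graphs with minimum degree at least 15 are antimagic, arXiv:2507.17302, 2025.

\bibitem{DY} K. Deng and X. Yu, Weighted antimagic labelings of graphs of minimum degree at least seven, arXiv:2612.08507, 2026.

\bibitem{Rodl} V. R\"odl, On a packing and covering problem, European J. Combin. 6 (1985), 69--78.

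\bibitem{RRS} V. R\"odl, A. Ruci\'nski, and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, Combin. Probab. Comput. 15 (2006), 229--251.

\bibitem{AAGH} A. Adamaszek, P. Allen, C. Grosu, and J. Hladk\'y, Almost all trees are almost graceful, Random Structures Algorithms 56 (2020), 948--987.

\bibitem{LPW} S. Letzter, A. Pokrovskiy, and E. Williams, On the gracesize of trees, arXiv:2511.11331, 2025.

\bibitem{MPS} R. Montgomery, A. Pokrovskiy, and B. Sudakov, Embedding rainbow trees with applications to graph labelling and decomposition, arXiv:1803.03316, 2018.

\bibitem{MP} A. M\"uyesser and A. Pokrovskiy, On the Graham--Sloane harmonious labelling conjecture, arXiv:2509.05280, 2025.

\bibitem{Kahn} J. Kahn, A linear programming perspective on the Frankl--R\"odl--Pippenger theorem, Random Structures Algorithms 8 (1996), 149--157.

\bibitem{McD} C. McDiarmid, On the method of bounded differences, in: Surveys in Combinatorics 1989, Cambridge Univ. Press, 1989, 148--188.

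\bibitem{Has} J. Haslegrave, Proof of a local antimagic conjecture, Discrete Math. Theor. Comput. Sci. 20 (2018), no. 1, Paper 18.

\end{thebibliography}
\end{document}
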